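# The Atiyah–Singer formula with a deformed wedge product: the extended Heisenberg calculus of an arbitrary distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local index formula for the extended Heisenberg calculus of an arbitrary subbundle of the tangent bundle. It holds for operators between arbitrary vector bundles, equivariantly and in families. The formula is that of Atiyah and Singer, with the wedge product replaced by an explicit deformation built from the Levi form. All integrals in it converge absolutely.

## 1. Introduction

### 1.1 Previous results

On a co-oriented contact manifold, the extended Heisenberg calculus of Epstein and Melrose [EM] contains both the classical and the Heisenberg pseudodifferential operators. Its index problem therefore includes those solved by Atiyah and Singer [AS] and by Boutet de Monvel [BdM]. Van Erp solved it for scalar operators [vE1]. Baum and van Erp computed the K-homology class of a Heisenberg elliptic operator [BvE].

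A *local* formula integrates a differential form computed directly from the symbol. The best local formulas for general symbols are due to Gorokhovsky and van Erp. They concern a single operator of order zero on a manifold with a contact form.

* Extending [GvE1], the main theorem of [GvE2] gives $\operatorname{ind}P=\int_M\chi(s(\sigma))\wedge\hat A(M)$ in the extended calculus, for operators on a trivial bundle. Here $s$ lifts the symbol to an auxiliary algebra, and $\chi$ is built from zeta-regularized traces and a residue. The authors note that it is non-trivial to recover the Atiyah–Singer formula from this.
* The paper [GvE3] gives a fixed-point formula in the Heisenberg calculus proper, for operators from a bundle to itself and groups preserving the contact form.

Families on contact fibrations are treated for Toeplitz operators in [F1] and for the contact degree in [F2].

Beyond contact manifolds there are the index theorems of van Erp [vE2], Mohsen [Mo], and Goffeng and Kuzmin [GK]. These apply a topological formula to a K-theory class that must first be extracted from the symbol, through the Connes–Thom isomorphism, the index of a Fredholm family, or a non-unique lift.

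### 1.2 Setting

Let $M\to B$ be a smooth fibre bundle with closed fibres of dimension $n\ge1$. The base is a compact manifold, possibly a point and possibly with corners. A compact Lie group $G$ acts on $M$, preserving each fibre. Let $T$ be the vertical tangent bundle and let $H\subset T$ be **any** invariant subbundle.

Choose an invariant metric and write $T=H\oplus N$ and $\zeta=(\xi,\tau)\in H^*\oplus N^*=T^*$. The Levi form is
$$\theta_\tau(X,X')=-\langle\tau,[X,X']\rangle,\qquad X,X'\in\Gamma(H).$$
Consider the two cylinders in $T^*$,
$$Z_H=\{|\tau|=1\},\qquad Z_{cl}=\{|\xi|=1\}.$$
They are vector bundles over $Y=S(N^*)$ and over $S(H^*)$ respectively. Both have the sphere bundle $Z_\infty=\{|\xi|=|\tau|=1\}$.

**Symbols.** Let $U$ be a Euclidean vector bundle over a compact manifold, with local base coordinates $y$ and linear fibre coordinates $u$. Let $S^m(U)$ consist of the functions with $|\partial_y^\alpha\partial_u^\beta f|\le C_{\alpha\beta}\langle u\rangle^{m-|\beta|}$. A form $\sum f_{IJ}\,dy^Idu^J$ has *order $m$* if $f_{IJ}\in S^{m-|J|}$. The operator $d$ preserves order.

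A smooth form $\alpha$ is *admissible* if, for $|u|\geq1$, it differs by a form of order $-1$ from the radial pull-back of a form $\alpha_\infty$ on $S(U)$.

Let $\mathcal A$ be the space of pairs $(\alpha_H,\alpha_{cl})$ of admissible forms on $Z_H$ and $Z_{cl}$ with the same $\alpha_\infty$. Its subspace $\Sigma$ of $0$-forms is the space of *extended symbols*. It contains the following.

* A classical symbol $p$ of order zero gives $\sigma_H=p(0,\tau)$ and $\sigma_{cl}=p|_{Z_{cl}}$.
* A Heisenberg symbol, with $p(t\xi,t^2\tau)=p(\xi,\tau)$ for $t>0$, gives $\sigma_H=p|_{Z_H}$ and $\sigma_{cl}=p(\xi,0)$.
* For a co-oriented contact structure, $Z_H=H^*\sqcup H^*$ and $Z_{cl}=S(H^*)\times\mathbb R$. A symbol $(w_+,w_-,f)$ of [GvE2] gives $\sigma_H=(w_+,w_-)$ and $\sigma_{cl}=f$, with $[0,1]$ viewed as the radial compactification of $\mathbb R$.

The corresponding operators are defined in §4.

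**The deformed wedge product.** Give $U$ a connection with local matrix $A$ and curvature $R$, and put $\psi=du+Au$. Write forms in terms of $y,dy,u,\psi$, and set $L_j=\partial/\partial u^j$ and $\iota_j=\partial/\partial\psi^j$. For a smooth field $q(v)=q^{jk}v_jv_k$ of real quadratic forms on $U^*$, with $q^{jk}$ symmetric, define
$$D_q=q^{jk}L_jL_k+(\nabla q)^{jk}\iota_jL_k+q^{jk}R^l_k\,\iota_j\iota_l,\qquad \mathcal G_q=e^{iD_q}.\tag{1}$$
The three terms commute and preserve the degree of forms. The first exponentiates to the fibrewise Fourier multiplier $e^{-iq(v)}$. The other two are nilpotent.

Fix an invariant connection on $W=Z_H\to Y$. Let $\Theta(v,v')=\frac12\theta(v,v')$, a quadratic form on $W^*\oplus W^*$, and let $\Delta:W\to W\oplus W$ be the diagonal. Define
$$\alpha\#\beta=\Delta^*\mathcal G_\Theta(\alpha\boxtimes\beta),\qquad \alpha\boxtimes\beta=\mathrm{pr}_1^*\alpha\wedge\mathrm{pr}_2^*\beta.\tag{2}$$
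On functions this is the usual Moyal product of Heisenberg symbols. On generators,
$$\xi^j\#\xi^k=\xi^j\xi^k+\tfrac i2\theta^{jk},\qquad \xi^j\#\psi^k=\xi^j\psi^k+\tfrac i4(\nabla\theta)^{jk},$$
$$\psi^j\#\psi^k=\psi^j\psi^k+\tfrac i4\big((R\theta)^{jk}+(R\theta)^{kj}\big).$$
On $Z_{cl}$ we let $\#$ be the ordinary wedge product.

**The Chern–Simons form.** Let $E,F$ be complex $G$-vector bundles on $M$ with invariant connections. Let $\sigma$ be an invariant $\operatorname{Hom}(E,F)$-valued extended symbol. Call it *elliptic* if it has a $\#$-inverse $\sigma^{-1}$ that is an extended symbol. In that case put
$$\omega=\sigma^{-1}\#\nabla\sigma,\qquad R_t=(1-t)R^E+t\,\sigma^{-1}\#R^F\sigma-t(1-t)\,\omega\#\omega,$$
$$\operatorname{cs}(\sigma)=\frac i{2\pi}\int_0^1\omega\#\exp_\#\Big(\frac i{2\pi}R_t\Big)\,dt.\tag{3}$$
The exponential is a finite sum.

**Fixed points.** Let $g\in G$, let $\mathcal N$ be the normal bundle of $M^g$, and let
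$$\mathcal I_g=\frac{\operatorname{Td}(T^g\otimes\mathbb C)}{\operatorname{ch}_g\lambda_{-1}(\mathcal N\otimes\mathbb C)}$$
be the usual closed Atiyah–Singer form on $M^g$. Let $M^g_0$ be the union of the components of $M^g$ of fibre dimension zero.

Orient the fibres of $T^{g*}\to B$ by $d\zeta_1dx_1d\zeta_2dx_2\cdots$. Orient $Z_H^g$ and $Z^g_{cl}$ as the boundaries of $\{|\tau|\le1\}$ and $\{|\xi|\le1\}$. In fibre integrals the fibre differentials are written first.

Over $Y^g$, split $W^*=H$ as $V_0\oplus V_1$, where $V_0=\ker(g-1)$ and $V_1=\operatorname{im}(g-1)$. Write $v=v_0+v_1$ accordingly. For a form $\alpha$ on $W|_{Y^g}$ define the *deformed restriction*
$$r_g\alpha=(\mathcal G_c\alpha)|_{Z_H^g},\qquad c(v)=\tfrac14\,\theta\big((g+1)(g-1)^{-1}v_1,\,v_1\big).\tag{4}$$
For $g=1$ it is the identity.

### 1.3 The result

**Theorem 1.** *Let $P$ be an invariant family of order zero operators from $E$ to $F$ with invariant elliptic extended symbol $\sigma$. Then $P$ is Fredholm, with $\operatorname{ind}P\in K^0(B)\otimes R(G)$. For every $g\in G$, in $H^{\mathrm{even}}(B;\mathbb C)$,*
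$$\begin{aligned}\operatorname{ch}_g(\operatorname{ind}P)={}&\int_{Z_H^g/B}r_g\operatorname{tr}\big(g\operatorname{cs}(\sigma_H)\big)\wedge\mathcal I_g+\int_{Z^g_{cl}/B}\operatorname{tr}\big(g\operatorname{cs}(\sigma_{cl})\big)\wedge\mathcal I_g\\&+\int_{M_0^g/B}(\operatorname{ch}_gE-\operatorname{ch}_gF)\wedge\mathcal I_g.\end{aligned}\tag{5}$$
*The integrals converge absolutely. In particular, for a single operator,*
$$\boxed{\ \operatorname{ind}P=\int_{Z_H\sqcup Z_{cl}}\operatorname{tr}\operatorname{cs}(\sigma)\wedge\operatorname{Td}(TM\otimes\mathbb C).\ }\tag{6}$$

Theorem 1 covers all the operators of [GvE1, GvE2, GvE3] and goes further in three ways.

1. **There is no hypothesis on $H$.** Its codimension is arbitrary, the rank of the Levi form may jump, and the osculating groups may vary from point to point. To my knowledge no local formula of this kind was known for general $H$, even for a single Heisenberg elliptic operator with no group action.
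2. **It is more general on contact manifolds.** It treats the extended calculus equivariantly, in families and with $E\ne F$. No co-orientation has to exist or be preserved.
3. **No regularization is needed.** The formula uses no regularized trace, residue or auxiliary lift. For classical symbols it is immediately the Atiyah–Singer formula.

We treat one subbundle $H$, that is, filtrations of depth two. Deeper filtrations are not covered.

We show that $\#$ makes $\mathcal A$ a differential graded algebra (§2) on which integration is a closed trace (§3). So the right side of (5) is homotopy invariant. After constructing the operators (§4), we show that every elliptic symbol is stably homotopic to a classical one (§5). This reduces Theorem 1 to the Atiyah–Singer theorem (§6).

Several ideas have precedents. The papers [GvE1, GvE2, GvE3] also use K-theory to reduce to a subalgebra, though not the classical one. The quadratic form $c$ appears in the orbital traces of [GvE3]. For constant $\theta$ and a flat bundle, (2) is the familiar twist of the de Rham complex; compare [CDV]. A mixed calculus for general distributions was introduced by Stein and Yung [SY]. We prove the order zero statement we need directly.

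## 2. The deformed de Rham algebra

Call a form on $U$ *tempered* if its coefficients satisfy $|\partial_y^\alpha\partial_u^\beta f|\le C_{\alpha\beta}\langle u\rangle^{m_\alpha}$, with $m_\alpha$ independent of $\beta$.

A form on $W\oplus W$ has *bi-order* $(m_1,m_2)$ if its coefficient $f$ of $dy^Id\xi^Jd\xi'^{J'}$ satisfies
$$|\partial_y^\alpha\partial_\xi^\beta\partial_{\xi'}^{\beta'}f|\le C\langle\xi\rangle^{m_1-|J|-|\beta|}\langle\xi'\rangle^{m_2-|J'|-|\beta'|}.$$
Finite sums of such forms with $m_1+m_2=m$ have *total order* $m$. Each $L_j$ and $\iota_j$ lowers order and total order by one. The map $\Delta^*$ sends total order $m$ to order $m$.

**Lemma 2.**

*(a) $\mathcal G_q$ preserves temperedness, order and total order. It is linear over forms on the base and commutes with pull-back along maps of the base. Moreover $\mathcal G_q\mathcal G_{q'}=\mathcal G_{q+q'}$, and*
$$\mathcal G_{q_1}-\mathcal G_{q_0}=iD_{q_1-q_0}\int_0^1\mathcal G_{(1-s)q_0+sq_1}\,ds.\tag{7}$$

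*(b) $\mathcal G_q$ commutes with $d$.*

*(c) If $\Lambda:U\to U'$ is a parallel bundle map, then $\mathcal G_q\Lambda^*=\Lambda^*\mathcal G_{q\circ\Lambda^t}$.*

*Proof.* (a) For each $K$ there are $K'$ and $C$ such that, locally uniformly in $q$,
$$|e^{iq(\partial)}f(u)|\le C\sup_w\,\langle w\rangle^{-K}\sum_{|\beta|\le K'}|\partial^\beta f(u+w)|.\tag{8}$$
To see this, use a translation-invariant partition of unity to write $f=\sum_\nu f_\nu(\cdot-\nu)$. Here $\nu$ runs over a lattice and the $f_\nu$ are supported in a fixed ball. Then
$$|u^\gamma e^{iq(\partial)}f_\nu(u)|\le C\|\partial^\gamma(e^{-iq}\hat f_\nu)\|_{L^1}\le C'\|f_\nu\|_{C^{K'}},$$
with $K'$ depending only on $|\gamma|$ and the rank. Use this for $|\gamma|\le K+\operatorname{rank}U+1$ and sum over $\nu$ to get (8).

The same series may be differentiated in parameters, which gives
$$\partial_y\big(e^{iq(\partial)}f\big)=e^{iq(\partial)}\big(\partial_yf+i(\partial_yq)(\partial)f\big).$$
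Together with (8) and Peetre's inequality, this proves the mapping properties. The remaining assertions hold because (1) is linear in $q$, natural in the base, and a polynomial in the graded commuting operators $L_j,\iota_j$ with coefficients from the base.

(b) The operator $\iota_j$ is contraction with a vertical coordinate field. Cartan's formula gives the graded commutator $[d,\iota_j]=L_j+A_j^k\iota_k$. This commutes with $d$, so
$$[d,L_j]=A_j^kL_k-R_j^k\iota_k.$$
Computing in a frame with $A=0$ at a given point, we find
$$D_q=[d,\,q^{jk}\iota_jL_k].\tag{9}$$
Hence $[d,D_q]=0$, and $\mathcal G_{-sq}\,d\,\mathcal G_{sq}$ has zero derivative in $s$.

(c) Since $\Lambda$ is parallel, $\Lambda^*u'=\Lambda u$ and $\Lambda^*\psi'=\Lambda\psi$. The chain rule and (9) give $D_q\Lambda^*=\Lambda^*D_{q\circ\Lambda^t}$. So $\mathcal G_{-sq}\Lambda^*\mathcal G_{sq\circ\Lambda^t}$ has zero derivative in $s$. ∎

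**Proposition 3.** *$(\mathcal A,\#,d)$ is a unital differential graded algebra, and $G$ acts on it by automorphisms. On $W$, multiplication on either side by a form pulled back from $Y$ is the ordinary wedge product.*

*Proof.* By (7), if $\alpha,\beta$ have orders $m,m'$, then $\alpha\#\beta-\alpha\wedge\beta$ has order $m+m'-2$. So a product of admissible forms is admissible, with limit $\alpha_\infty\wedge\beta_\infty$. The Leibniz rule follows from Lemma 2(b).

By Lemma 2(a,c), both $(\alpha\#\beta)\#\gamma$ and $\alpha\#(\beta\#\gamma)$ are the restriction to the triple diagonal of $\mathcal G_q(\alpha\boxtimes\beta\boxtimes\gamma)$, where
$$q=\Theta(v,v')+\Theta(v,v'')+\Theta(v',v'').$$
This proves associativity. Lemma 2(c), applied to the two projections, gives $1\#\alpha=\alpha=\alpha\#1$. Linearity over forms on $Y$ then gives the last assertion. Finally, all the data are $G$-invariant. ∎

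This argument works for any smooth invariant field of skew forms $\theta$ on $W^*$.

Forms from $M$ are graded central in $\mathcal A$. We may therefore take coefficients in $\operatorname{Hom}(E,F)$, obtaining $\mathcal A(E,F)$, and $\nabla$ satisfies the Leibniz rule for $\#$.

## 3. Integration is a closed trace

Fix $g\in G$ and work over $Y^g$. There $g$ acts on $W$ by a parallel automorphism, whose transpose is the action of $g^{-1}$ on $W^*$. Its fixed subbundle $W_0=Z_H^g$ is parallel. Let $h$ be the rank of $W_0$.

If $h>0$, a radial pull-back from $S(W_0)$ is annihilated by contraction with the Euler field, so it has no component of vertical degree $h$. The top vertical coefficient of an admissible form on $W_0$ thus lies in $S^{-h-1}$. **Admissible forms are therefore absolutely integrable along the fibres.** The same holds on $Z_{cl}^g$.

By Lemma 2, $r_g$ commutes with $d$. For admissible $\alpha$, the difference $r_g\alpha-\alpha|_{W_0}$ has order $-2$.

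**Lemma 4.** *For admissible forms $\alpha,\beta$ on $W|_{Y^g}$,*
$$\int_{W_0/Y^g}r_g\big(g^*\alpha\#\beta-(-1)^{|\alpha||\beta|}\beta\#\alpha\big)=0.$$

The statement is local on $Y^g$, so any local orientation of $W_0$ may be used.

*Proof.* Invariance of $\theta$ gives $\theta(V_0,V_1)=0$. It also shows that $C=(g+1)(g-1)^{-1}$ satisfies $\theta(Cv_1,v_1')=-\theta(v_1,Cv_1')$. Hence $c$ is $g$-invariant, and its symmetric bilinear form is $\frac14\theta(Cv_1,v_1')$.

Let $\delta:W_0\to W\oplus W$ be the diagonal embedding. Apply Lemma 2(c) to $\Delta$, to $g\oplus1$ and to the interchange of the two summands. Since $(g\oplus1)\delta=\delta$, the integrand equals $\delta^*(\mathcal G_{q_1}-\mathcal G_{q_0})(\alpha\boxtimes\beta)$, where
$$q_1=c(g^{-1}v+v')+\tfrac12\theta(g^{-1}v,v'),\qquad q_0=c(v+v')-\tfrac12\theta(v,v').$$
On $V_1$ we have $C(g^{-1}-1)=-(g^{-1}+1)$. Therefore
$$q:=q_1-q_0=\tfrac12\theta\big(C(g^{-1}-1)v_1,v_1'\big)+\tfrac12\theta\big((g^{-1}+1)v,v'\big)=\theta(v_0,v_0').$$
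This vanishes on the annihilator $\{v_0+v_0'=0\}$ of $\delta(W_0)$.

Choose a frame of $W\oplus W$ whose first $h$ vectors span $\delta(W_0)$. Then $q^{jk}=0$ when $j,k>h$. Since this subbundle is parallel, also $(\nabla q)^{jk}=0$ when $j,k>h$, and $R^l_k=0$ when $k\le h<l$. Thus every term of $D_q$ contains some $L_a$ or $\iota_a$ with $a\le h$.

By (7), the integrand is therefore $\sum_{a\le h}(L_a\phi_a+\iota_a\phi_a')$, where $\phi_a,\phi'_a$ are forms of order $-1$ on $W_0$. The form $\iota_a\phi'_a$ has no top vertical component. The top vertical coefficient of $L_a\phi_a$ is a partial derivative of a function in $S^{-h-1}$, so it integrates to zero. ∎

For invariant $\alpha\in\mathcal A(E,E)$ define the form on $B$
$$\mathcal T_g(\alpha)=\int_{Z_H^g/B}r_g\operatorname{tr}(g\alpha_H)\wedge\mathcal I_g+\int_{Z_{cl}^g/B}\operatorname{tr}(g\alpha_{cl})\wedge\mathcal I_g.$$

**Proposition 5.**

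*(a) For invariant $\alpha\in\mathcal A(E,F)$ and $\beta\in\mathcal A(F,E)$, we have $\mathcal T_g(\alpha\#\beta)=(-1)^{|\alpha||\beta|}\mathcal T_g(\beta\#\alpha)$.*

*(b) $\mathcal T_g(\nabla\alpha)=-d\,\mathcal T_g(\alpha)$.*

*(c) $\mathcal T_g(\operatorname{cs}\sigma)$ is closed. If $\sigma$ is an elliptic symbol for the family $M\times[0,1]\to B\times[0,1]$, its two ends give the same class in $H^*(B;\mathbb C)$.*

*Proof.* (a) Over $Y^g$, invariance says that $g^F\alpha=(g^*\alpha)g^E$, where $g^*$ acts on the matrix entries. Hence $\operatorname{tr}(g^F\alpha\#\beta)=\operatorname{tr}(g^*\alpha\#g^E\beta)$. Now apply Lemma 4 entrywise. On $Z_{cl}^g$ the identity holds pointwise, since there $\alpha$ and $\beta$ commute with $g$.

(b) Over $M^g$ we have $\operatorname{tr}(g\nabla\alpha)=d\operatorname{tr}(g\alpha)$. Truncate the two cylinders at radius $\rho$ and apply Stokes' theorem along the fibres, which are odd-dimensional. Forms of order $-1$ contribute $O(1/\rho)$ to the boundary terms. So both boundary terms tend to integrals of $\operatorname{tr}(g\alpha_\infty)\wedge\mathcal I_g$ over $Z_\infty^g/B$. They cancel, because the two faces of $\{|\xi|\le1,|\tau|\le1\}$ induce opposite orientations on their common boundary.

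(c) Since $\nabla\omega=-\omega\#\omega+\sigma^{-1}\#R^F\sigma-R^E$, the element $R_t$ is the curvature of $\nabla_t=\nabla^E+t\omega$. Thus $\nabla_tR_t=0$ and $\dot R_t=\nabla_t\omega$. By (a),
$$\frac d{dt}\mathcal T_g\big(e_\#^{iR_t/2\pi}\big)=\frac i{2\pi}\mathcal T_g\big(\nabla(\omega\#e_\#^{iR_t/2\pi})\big).$$
Integrating in $t$ and using (a) and (b) gives
$$-d\,\mathcal T_g(\operatorname{cs}\sigma)=\mathcal T_g(e^{iR^F/2\pi})-\mathcal T_g(e^{iR^E/2\pi}).$$
Both terms on the right vanish, because their integrands are pulled back from $M^g$. Indeed, each nonempty fibre of a cylinder over $M^g$ either has positive dimension or consists of two oppositely oriented points.

The last assertion follows from closedness over $B\times[0,1]$. ∎

## 4. The operators

Families of operators act on the Hilbert $C(B)$-modules of fibrewise $L^2$ sections. "Compact" means a uniform norm limit of continuous families of smoothing operators. All estimates below are uniform in the parameter in $B$, which we suppress.

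In a chart, let $S^m_{1/2}$ be the class of amplitudes with
$$|\partial_{x,x'}^\alpha\partial_\zeta^\beta a(x,x',\zeta)|\le C_{\alpha\beta}\langle\zeta\rangle^{m+(|\alpha|-|\beta|)/2}.$$
We use two standard theorems.

* An amplitude in $S^0_{1/2}$ defines an $L^2$-bounded operator, with norm bounded by finitely many seminorms. The same holds for amplitudes all of whose derivatives are bounded [CV].
* The Weyl product $a\circ b$ of two symbols in $S^0_{1/2}$ lies in $S^0_{1/2}$ [Hö, Theorem 18.5.4].

The first has the following consequence.

**(K)** *An amplitude $a\in S^0_{1/2}$ that is compactly supported in $(x,x')$ and tends uniformly to zero as $\zeta\to\infty$ defines a compact operator.*

Indeed, interpolate between derivatives on boxes of size $|\zeta|^{-1/2}$ in $(x,x')$ and $|\zeta|^{1/2}$ in $\zeta$. This shows that all the weighted derivatives of $a$ tend to zero. So $a$ is the limit in $S^0_{1/2}$ of its smooth truncations in $\zeta$.

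### 4.1 Definition

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. Put
$$\hat\xi=\xi/|\xi|,\quad\hat\tau=\tau/|\tau|,\quad\tilde\xi=\xi/|\tau|^{1/2},\quad\tilde\tau=\tau/|\xi|.$$
To $\sigma\in\Sigma$ attach the smooth function on $T^*$
$$a_\sigma=\chi(|\zeta|)\Big[\chi(|\tilde\tau|)\sigma_H(\tilde\xi,\hat\tau)+\chi(|\tilde\xi|)\sigma_{cl}(\hat\xi,\tilde\tau)-\chi(|\tilde\xi|)\chi(|\tilde\tau|)\sigma_\infty(\hat\xi,\hat\tau)\Big].$$
If $\zeta\to\infty$ with $\tilde\xi$ bounded, then $|\tilde\tau|\to\infty$. Hence, as $\zeta\to\infty$,
$$a_\sigma=\begin{cases}\sigma_H(\tilde\xi,\hat\tau)+o(1)&\text{if $\tilde\xi$ stays bounded,}\\ \sigma_{cl}(\hat\xi,\tilde\tau)+o(1)&\text{if }|\tilde\xi|\to\infty.\end{cases}\tag{10}$$

For $|\zeta|\ge1$ we have $|\tau|\ge|\zeta|/2$ on the support of $\chi(|\tilde\tau|)$, and $|\xi|\ge|\zeta|^{1/2}/2$ on the support of $\chi(|\tilde\xi|)$. So, in orthonormal frames of $H$ and $N$, each $(\xi,\tau)$-derivative of $a_\sigma$ gains $|\zeta|^{-1/2}$ and $x$-derivatives lose nothing. In canonical coordinates an $x$-derivative acquires a term $O(|\zeta|)\partial_{\xi,\tau}$. Thus $a_\sigma\in S^0_{1/2}$.

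Let $\exp$ be the fibrewise exponential map of an invariant connection on $T$. Define $\operatorname{Op}(\sigma)$ to be the operator whose kernel at $(\exp_m\frac v2,\exp_m(-\frac v2))$ is
$$\varphi(|v|)\,(2\pi)^{-n}\int_{T_m^*}e^{i\langle\zeta,v\rangle}a_\sigma(m,\zeta)\,d\zeta.\tag{11}$$
Here $\varphi$ is a cut-off with small support, equal to $1$ near $0$. The map $\operatorname{Op}$ is linear and equivariant. For bundles, embed $E$ and $F$ equivariantly in product bundles and compress.

We say that **$P$ has extended symbol $\sigma$** if $P-\operatorname{Op}(\sigma)$ is compact.

**Lemma 6.** *$\operatorname{Op}(\sigma)$ is bounded and adjointable. Modulo compact operators, it commutes with $C^\infty(M)$ and agrees in each chart with the Weyl operator of $a_\sigma$.*

*Proof.* Let $x,x'=\exp_m(\pm v/2)$, and put $\bar x=(x+x')/2$ and $w=x-x'$. As functions of $(\bar x,w)$, the point $m$ is even in $w$ and $v$ is odd. Hence $m=\bar x+O(|w|^2)$ and $v=Qw$, with a smooth matrix $Q=1+O(|w|^2)$.

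After a linear substitution in $\zeta$, the amplitude of (11) is $\rho(\bar x,w)\,a_\sigma(m,Q^{-t}\zeta)$, with $\rho$ smooth and $\rho(\bar x,0)=1$. It lies in $S^0_{1/2}$, which gives uniform boundedness. The family and its adjoint depend continuously on the parameter when applied to smooth functions, so the family is adjointable.

By the mean value formula, this amplitude differs from $a_\sigma(\bar x,\zeta)$ by
$$\sum w_jb_j+\sum w_jw_kb_{jk},\qquad b_j\in S^0_{1/2},\quad b_{jk}\in S^{1/2}_{1/2}.$$
Integration by parts in $\zeta$ turns the difference into an amplitude in $S_{1/2}^{-1/2}$, and (K) applies. The commutator with a function has an amplitude of the form $\sum w_jb_j$ and is treated in the same way. ∎

By (K) and Lemma 6, neither the connection nor the choice of a symbol in $S^0_{1/2}$ satisfying (10) matters modulo compact operators. So our class contains the classical operators of order zero. It contains the order zero Epstein–Melrose operators, which are defined by (11); see [vE1, §§2–3].

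It also contains the order zero Heisenberg operators for any $H$. These are defined by kernels in the exponential coordinates of an adapted local frame, which are those of (11) for the flat connection of that frame. Moving the base point of the kernel from an endpoint to the midpoint changes only lower order terms.

### 4.2 Composition

**Proposition 7.** *$\operatorname{Op}(\sigma)\operatorname{Op}(\sigma')-\operatorname{Op}(\sigma\#\sigma')$ is compact.*

*Proof.* By Lemma 6 and a partition of unity, we may assume that $\sigma,\sigma'$ are supported over a chart and use Weyl operators. Put $a=a_\sigma$ and $b=a_{\sigma'}$. By (K), it suffices to show that $a\circ b-a_{\sigma\#\sigma'}$ tends to zero along every sequence $(x_k,\zeta_k)$ with $x_k$ convergent and $\lambda_k=|\zeta_k|\to\infty$. The parameter in $B$ may also vary with $k$. We pass to subsequences freely.

Put $a_k(z,\eta)=a(x_k+\lambda_k^{-1/2}z,\ \zeta_k+\lambda_k^{1/2}\eta)$, and define $b_k$ likewise. This substitution is symplectic, so
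$$(a\circ b)(x_k,\zeta_k)=\pi^{-2n}\int e^{2i(z\cdot\eta'-z'\cdot\eta)}a_k(z,\eta)\,b_k(z',\eta')\,dz\,d\eta\,dz'd\eta'.\tag{12}$$
The ratio $\langle\zeta_k+\lambda_k^{1/2}\eta\rangle/\lambda_k$ lies between $C^{-1}\langle\eta\rangle^{-2}$ and $C\langle\eta\rangle$. Hence, uniformly in $k$,
$$|\partial_z^\alpha\partial_\eta^\beta a_k|+|\partial_z^\alpha\partial_\eta^\beta b_k|\le C_{\alpha\beta}\langle\eta\rangle^{|\alpha|/2+|\beta|}.$$
Integrate by parts $2n$ times in each of $\eta,\eta'$, and then $8n$ times in each of $z,z'$. The integrand in (12) becomes bounded by $C(\langle z\rangle\langle z'\rangle\langle\eta\rangle\langle\eta'\rangle)^{-2n}$.

Suppose $a_k\to a_*$ and $b_k\to b_*$ locally uniformly. The bounds above give convergence in $C^\infty_{\rm loc}$, and by dominated convergence (12) tends to $(a_*\circ b_*)(0)$.

It remains to find these limits. For bounded $(z,\eta)$, the substitution changes $\xi$ and $\tau$ by $O(\lambda_k^{1/2})$. There are two cases.

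*Case 1: $|\xi_k|/\lambda_k^{1/2}\to\infty$.* The changes are $o(|\xi_k|)$ and $|\tilde\xi|\to\infty$. We may assume that $(x_k,\hat\xi_k,\tilde\tau_k)$ converges to a point $e$ of the radial compactification $\bar Z_{cl}$. By (10), $a_*$ and $b_*$ are the constants $\sigma_{cl}(e)$ and $\sigma'_{cl}(e)$. Their product is also the limit of $a_{\sigma\#\sigma'}(x_k,\zeta_k)$.

*Case 2: $\xi_k/\lambda_k^{1/2}\to\xi_*$.* We may assume that $\zeta_k/\lambda_k\to(0,\tau_*)$. Let $X_j$ be the frame of $H$. Let $\ell^j(z,\eta)$ be the differential of $\langle\zeta,X_j(x)\rangle$ at the limit of $(x_k,\zeta_k/\lambda_k)$. Taylor's formula and (10) give
$$a_*=\sigma_H(\xi_*+\ell,\tau_*),\qquad b_*=\sigma_H'(\xi_*+\ell,\tau_*).$$
Moreover
$$\partial_z\ell^j\cdot\partial_\eta\ell^l-\partial_\eta\ell^j\cdot\partial_z\ell^l=-\langle\tau_*,[X_j,X_l]\rangle=\theta_{\tau_*}(X_j,X_l).$$
The Weyl product is given by $\exp\frac i2(\partial_z\cdot\partial_{\eta'}-\partial_\eta\cdot\partial_{z'})$. Lemma 2(c), applied over a point to $\ell\oplus\ell$, therefore gives
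$$(a_*\circ b_*)(0)=(\sigma_H\#\sigma_H')(\xi_*,\tau_*).$$
By (10), this is again the limit of $a_{\sigma\#\sigma'}(x_k,\zeta_k)$. ∎

## 5. Deformation to a classical symbol

### 5.1 The C\*-algebra of symbols

For $a\in S^0(W)$ and $y\in Y$, consider $f\mapsto a_y\#f$ on $L^2(W_y)$. This is a Weyl operator whose symbol is $a_y$ composed with a surjective linear map. By [CV], its norm is bounded by finitely many sup norms of $\xi$-derivatives of $a$. Thus
$$\|\sigma\|=\max\Big(\sup_y\|\sigma_{H,y}\#\,\cdot\,\|,\ \sup|\sigma_{cl}|\Big)$$
is a C\*-norm on $\Sigma$, with complex conjugation as involution. The group $G$ acts continuously on the completion $\bar\Sigma$.

Let $J$ be the closure of the ideal $S^{-\infty}(W)$. There is an exact sequence
$$0\to J\to\bar\Sigma\to C(\bar Z_{cl})\to0.\tag{13}$$
Indeed, truncation shows that $S^{-1}(W)\subset J$. So $\bar\Sigma/J$ is a C\*-completion of the algebra of admissible functions on $Z_{cl}$, and it surjects onto $C(\bar Z_{cl})$. If $f$ is admissible and $t>\sup|f|$, then $t^2-|f|^2$ is the square of a real admissible function. Hence the quotient norm is the sup norm.

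**Lemma 8.** *A matrix over $\Sigma$ that is invertible over $\bar\Sigma$ is invertible over $\Sigma$.*

*Proof.* We omit matrices from the notation. First let $z\in S^{-\infty}(W)$ with $\|z\|<1$. In a local frame, (2) gives
$$\begin{aligned}\partial_j(a\#b)&=\partial_ja\#b+a\#\partial_jb,\\ \xi^j(a\#b)&=(\xi^ja)\#b-\tfrac i2\theta^{jl}\,a\#\partial_lb,\\ \partial_y(a\#b)&=\partial_ya\#b+a\#\partial_yb+\tfrac i2(\partial_y\theta^{jl})\,\partial_ja\#\partial_lb.\end{aligned}$$
Apply $r$ of these operations to $z^{\#k}$. The result is a sum of $O(k^{2r})$ products of $k$ factors, with bounded coefficients. In each product at most $2r$ factors differ from $z$, and these belong to a fixed finite set of Schwartz symbols.

Estimate the last factor in $L^2(W_y)$ and the others in operator norm. The sum then has $L^2$ norm $O(k^{2r}\|z\|^{k-2r-1})$, locally uniformly in $y$. By Sobolev embedding, $\sum_{k\ge1}z^{\#k}$ converges in $S^{-\infty}(W)$. So $1-z$ is invertible in $\Sigma$.

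Now let $\sigma\in\Sigma$ be invertible in $\bar\Sigma$. By (13), $\sigma_{cl}$ is invertible on $\bar Z_{cl}$, and its inverse is admissible. Extend that inverse to $b\in\Sigma$, so that $1-\sigma\#b\in S^{-1}(W)$. Asymptotic summation of the Neumann series lets us modify $b$ so that $e=1-\sigma\#b\in S^{-\infty}(W)$.

Since $\sigma^{-1}e\in J$, there is $f\in S^{-\infty}(W)$ with $\|e-\sigma\#f\|<1$. Then $\sigma\#(b+f)=1-z$ with $z$ as above. So $\sigma$ has a right inverse in $\Sigma$, which must equal $\sigma^{-1}$. ∎

### 5.2 K-theory

We use standard properties of $K^G_*$ for compact $G$ [Ph]: exactness, continuity, compatibility with induction, and $K_*^G(A)=K_*(A\rtimes G)$. For unital $A$, the group $K_1^G(A)$ consists of stable homotopy classes of invertible elements of $(A\otimes\operatorname{End}V)^G$, where $V$ runs over finite-dimensional representations.

We also use the following theorem [ELPW, Corollary 1.11]. Its Baum–Connes hypothesis holds for amenable groups by the theorem of Higson and Kasparov.

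**(T)** *Let $\Gamma$ be an amenable second countable locally compact group, and let $\Omega$ be a Borel $2$-cocycle on $\Gamma$ with values in $C([0,1],\mathbb T)$. Then each evaluation $C([0,1])\rtimes_\Omega\Gamma\to C^*(\Gamma,\Omega_s)$ induces an isomorphism in K-theory.*

**Proposition 9.** *The inclusion of classical symbols $\kappa:C(S(T^*))\to\bar\Sigma$ induces an isomorphism on $K_*^G$.*

*Proof.* Let $I=[0,1]$. Repeat the construction of $J\subset\bar\Sigma$ over $M\times I$, using the form $s\theta$ at $s\in I$. Call the result $J_I\subset\bar\Sigma_I$. For $s=0,1$ there are evaluations $e_s$ onto the algebras $J_s\subset\bar\Sigma_s$ defined by $s\theta$, and $\bar\Sigma_1=\bar\Sigma$.

Classical symbols are constant along the fibres of $W$, so they multiply pointwise for every $s$. Hence $\kappa=e_1\kappa_I$, where $\kappa_I:C(S(T^*))\to\bar\Sigma_I$ is the homomorphism that is constant in $s$. It suffices to show that $e_0\kappa_I$, $e_0$ and $e_1$ induce isomorphisms.

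*Step 1: the commutative end.* We have $\bar\Sigma_0=C(\bar Z)$, where $\bar Z=\bar Z_H\cup_{Z_\infty}\bar Z_{cl}$. The map $e_0\kappa_I$ is pull-back by $\beta:\bar Z\to S(T^*)$, which equals $(0,\tau)$ on $Z_H$ and $\zeta/|\zeta|$ on $Z_{cl}$.

The maps $(\xi/\langle\xi\rangle,\tau)$ on $Z_H$ and $(\xi,\tau/\langle\tau\rangle)$ on $Z_{cl}$ define a homeomorphism $\beta'$ from $\bar Z$ onto $\{\max(|\xi|,|\tau|)=1\}$. Since $\langle\beta,\beta'\rangle>0$, the map $\beta$ is equivariantly homotopic to the homeomorphism $\beta'/|\beta'|$. So $e_0\kappa_I$ induces an isomorphism.

*Step 2: the evaluations over one orbit.* By (13) and the five lemma, it remains to show that $K_*^G(D)=0$, where $D=\ker(e_s:J_I\to J_s)$. This is a $G$-$C(Y)$-algebra. For a closed invariant set $X\subset Y$, put $D_X=D/\overline{C_0(Y\setminus X)D}$.

The fibrewise Fourier transform turns $\#$ into convolution twisted by $e^{-is\theta(v,v')/2}$. The fibres of $J_I$ and $J_s$ at $y$ are C\*-completions of the corresponding twisted convolution algebras of $W_y^*$. Their norms are bounded above by the $L^1$ norm and below by the reduced norm. By amenability, they are the twisted crossed product and the twisted group algebra.

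After crossing with the stabilizer $G_y$, the map between these fibres is the evaluation in (T) for the amenable group $W_y^*\rtimes G_y$. Thus $K_*^{G_y}(D_y)=0$. Induction from $G_y$ to $G$ gives $K_*^G(D_{Gy})=0$.

*Step 3: globalization.* This is a standard fibrewise argument; compare [Da]. The orbit space $Y/G$ is compact, metrizable and finite-dimensional, so there is an invariant continuous map $f:Y\to\mathbb R^d$ separating orbits. We show that $K_*^G(D_{f^{-1}Q})=0$ for every compact box $Q$, by induction on $\dim Q$. Step 2 is the case $\dim Q=0$.

Bisect $Q$. The two halves meet in a box of lower dimension. By Mayer–Vietoris, a nonzero class over $Q$ remains nonzero over one of the halves. Repeating this gives nested boxes $Q_k$, shrinking to a point $x$, over each of which the class is nonzero. But $\varinjlim D_{f^{-1}Q_k}=D_{f^{-1}(x)}$ has zero K-theory, which contradicts continuity.

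Taking $Q\supset f(Y)$ finishes the proof. ∎

**Corollary 10.** *After adding the identity of a $G$-vector bundle, every invariant elliptic symbol is joined to a classical one by a piecewise linear path of invariant elliptic symbols. Each segment is an elliptic symbol over $B\times[0,1]$.*

*Proof.* The symbol $\sigma$ shows that $[E]=[F]$ in $K_0^G(\bar\Sigma)$. By injectivity of $\kappa_*$, the same holds in $K_G^0(S(T^*))$. After stabilizing, there is therefore an invariant classical elliptic symbol $p:E\to F$, and we may assume $E=M\times V$.

Now $p^{-1}\#\sigma$ defines a class in $K_1^G(\bar\Sigma)$. By surjectivity of $\kappa_*$, after a further stabilization it is joined to a classical symbol by a path of invertible elements of $(\bar\Sigma\otimes\operatorname{End}V)^G$. By density and averaging over $G$, we may take the path piecewise linear, with vertices over $\Sigma$ and with a smooth classical endpoint.

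Lemma 8, applied to $M\times[0,1]\to B\times[0,1]$, shows that each segment is elliptic. Multiply the path by $p$. ∎

## 6. Proof of Theorem 1

By Proposition 7, $\operatorname{Op}(\sigma^{-1})$ inverts $P$ modulo compact operators. So $P$ is Fredholm and $\operatorname{ind}P=\operatorname{ind}\operatorname{Op}(\sigma)$. Absolute convergence was shown in §3.

The first two terms of (5) add up to $\mathcal T_g(\operatorname{cs}\sigma)$. Neither side of (5) changes when we add the identity of a bundle, with the same connection on source and target.

Along the path of Corollary 10, the operators $\operatorname{Op}(\sigma_t)$ form a norm-continuous path of invariant Fredholm families. So the left side of (5) is constant. The right side is constant by Proposition 5(c). We may therefore assume that $\sigma$ comes from a classical symbol $p$ and that $P$ is a classical family.

The Atiyah–Singer theorem for equivariant families ([AS]; see also [LM, §1]) states, with our orientation, that
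$$\operatorname{ch}_g(\operatorname{ind}P)=\int_{T^{g*}/B}\operatorname{ch}_g[p]\wedge\mathcal I_g.$$
The compactly supported class $\operatorname{ch}_g[p]$ is represented by
$$\operatorname{ch}_gE-\operatorname{ch}_gF+d\big(\chi(|\zeta|)\operatorname{tr}(g\operatorname{cs}p)\big),$$
where $\operatorname{cs}p$ is (3) with the ordinary wedge product. Over $M_0^g$ this gives the last term of (5). Over the other components, Stokes' theorem gives, up to an exact form,
$$\int_{S(T^{g*})/B}\operatorname{tr}(g\operatorname{cs}p)\wedge\mathcal I_g.\tag{14}$$

It remains to compare (14) with $\mathcal T_g(\operatorname{cs}\sigma)$. Since $\sigma_H=p(0,\tau)$ is pulled back from $Y$, the form $\operatorname{cs}(\sigma_H)$ is the pull-back of the ordinary Chern–Simons form, and $r_g$ acts on its trace as plain restriction. Consider each component of $M^g$ separately.

* If $H^g\ne0$, the integral over $Z_H^g$ vanishes, because its integrand contains no $d\xi$. Radial projection identifies $Z_{cl}^g$, preserving orientation, with an open subset of full measure in $S(T^{g*})$. So the integral over $Z^g_{cl}$ equals (14).
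* If $H^g=0$, then $Z_{cl}^g$ is empty and $Z_H^g=S(T^{g*})$. We again obtain (14).

This proves (5). Formula (6) is the case where $B$ is a point and $g=1$. ∎

## 7. Two illustrations

**Trivial bundles.** Let $H$ and $N\neq0$ be trivial, with no condition on the Levi form. Let $P$ be a single Heisenberg elliptic system of order zero. Then $\sigma_{cl}$ is independent of $\tau$, so the integral over $Z_{cl}$ vanishes. With trivial connections $R_t=-t(1-t)\,\omega\#\omega$, and (6) becomes
$$\operatorname{ind}P=-\frac{(n-1)!}{(2\pi i)^n(2n-1)!}\int_{|\tau|=1}\operatorname{tr}\,(\sigma_H^{-1}\#\,d\sigma_H)^{\#(2n-1)}.$$
This is the Fedosov–Hörmander formula [Hö, §19.3] with $\wedge$ replaced by $\#$.

**A consistency check.** This computation is not used above. Let $M^3$ have contact form $\alpha$, orientation $\alpha\wedge d\alpha$, a compatible metric, and a unitary connection on $H$ with first Chern form $c_1$.

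The Toeplitz operator of $f:M\to GL_r(\mathbb C)$, extended by the identity, has symbol $1+(f-1)\Pi$ on $\{\tau=\alpha\}$ and $1$ elsewhere. Here $\Pi=2e^{-|\xi|^2}$ is the vacuum projection. From (2) one finds
$$\frac i{2\pi}\,\Pi\#d\Pi\#d\Pi=\Pi\cdot\Big(\frac{c_1}2-\frac{\psi^1\psi^2}{2\pi}\Big).$$
The fibre integral of the Chern character of $\Pi$ is therefore $1+c_1/2$. By multiplicativity of the Chern character, (6) gives $\int_M\operatorname{tr}\operatorname{cs}(f)\wedge(1+c_1/2)$, which is Boutet de Monvel's formula. The term $c_1/2$ comes entirely from the curvature term in $\psi^j\#\psi^k$.
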